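\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\HH}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\Path}{\mathscr C}
\newcommand{\Good}{\mathscr G}
\newcommand{\Exp}{\mathscr E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\xn}[1]{\|#1\|_{\XX}}
\allowdisplaybreaks

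\begin{document}

\title[Singularity of transition probabilities for the Euler equations]{Singularity of transition probabilities for the two-dimensional Euler equations with additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Euler equations on the two-dimensional torus, with or without friction, driven by an additive noise with a sufficiently steep power-law spectrum. We prove that, for smooth initial data, the vorticity at a single time almost surely determines the elapsed time and the whole previous trajectory. Transition probabilities issued from distinct smooth data are therefore mutually singular, and they never converge to equilibrium in total variation. With a viscosity of any positive fractional order they are instead equivalent.
\end{abstract}

\keywords{stochastic Euler equations; strong Feller property; singularity of measures; microlocal defect measures; inviscid limit}
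\subjclass[2020]{60H15, 35Q31, 60G30}

\maketitle

\section{Introduction}

This paper concerns the transition probabilities of a randomly forced incompressible fluid on the torus $\T^2$, whose vorticity solves
\begin{equation}\label{intro_eq}
\left\{
\begin{array}{l}
d\omega+\big(u\cdot\nabla\omega+\gamma\omega+\nu(-\Delta)^\alpha\omega\big)dt=dW,\qquad t\geq0,\\[1mm]
u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_0.
\end{array}
\right.
\end{equation}
The constant $\gamma\geq0$ is a friction coefficient, $\nu\geq0$ is a viscosity, $\alpha\in(0,1]$, and $W$ is a spatially homogeneous Wiener process. The model case is $W=(-\Delta)^{-(h+1)/2}\widetilde W$, with $\widetilde W$ cylindrical and $h>2$. Its paths lie in $H^\sigma$ exactly for $\sigma<h$. We denote by $P_T^\nu(\omega_0,\cdot)$ the law of the solution at time $T$. We ask how much dissipation is needed for these laws to be equivalent, or at least not mutually singular.

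For the Navier--Stokes equations the question goes back to Flandoli and Maslowski \cite{FM} and Ferrario \cite{Fer}. They obtained the strong Feller property and irreducibility, hence the equivalence of the transition probabilities and the uniqueness of the invariant measure. Hairer and Mattingly \cite{HM} showed that an asymptotic form of the strong Feller property is enough for uniqueness, and Constantin, Glatt-Holtz and Vicol \cite{CGV} used it to reach every $\alpha>0$. Recently Coe, Hairer and Tolomeo \cite{CHT} proved that for $\nu>0$ and $\alpha>2/3$ the transition probabilities are even equivalent to a Gaussian measure. They point out that their proof of the strong Feller property stops at $\alpha=2/3$.

Much less is known at the end point $\nu=0$, where \eqref{intro_eq} is the damped Euler system of two-dimensional turbulence. Smooth solutions are global \cite{GV}, and for $\gamma>0$ an invariant measure was constructed by Bessaih and Ferrario \cite{BF}. Convergence to equilibrium is a well-known problem, discussed in \cite{CGV,KTW}; exponential mixing for bounded random forces and strong friction is proved in \cite{BFZ}.

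When $\nu=0$ one cannot expect the strong Feller property on a whole Sobolev space, because the dynamics does not smooth rough data. The relevant question concerns smooth data. In the model case, if the transport term is removed, any two smooth data give equivalent laws by the Cameron--Martin theorem. Regularity in smooth directions also holds for semilinear damped wave and beam equations, where it is a basic tool in the proof of unique ergodicity \cite{Tol}. As far as we know, it has not been decided whether the Euler equations have any property of this kind.

We show that they have none. By Theorem \ref{thm:main}, there is a single Borel map which, applied to $\omega_T$, almost surely returns $T$ and the trajectory $(\omega_t)_{t\leq T}$, whatever the datum $\omega_0\in H^h$. Thus the measures $P^0_T(\omega_0,\cdot)$, with $T\geq0$ and $\omega_0\in H^h$, are pairwise singular, and each of them is singular with respect to every invariant measure (Corollary \ref{cor:main}). A short coupling argument gives equivalence and the strong Feller property for all $\nu>0$ and $\alpha>0$ (Theorem \ref{thm:viscous}). For the noises above, the threshold is therefore $\alpha=0$ and not $2/3$.

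Singularity results for related equations usually compare a nonlinear evolution with a Gaussian measure. We mention \cite{HKN} for singular stochastic equations, \cite{BL,dSL} for obstructions to quasi-invariance under the Euler flow and transport flows, and \cite{NT} for the Navier--Stokes flow with random data. Our statement is closer to the reconstruction property of stochastic delay equations \cite{RRG,Sch}, which is proved by computing quadratic variations repeatedly. There the past enters the diffusion coefficient explicitly, whereas the noise in \eqref{intro_eq} is additive. The proof has three ingredients.
\begin{itemize}
\item The small scales created by the noise at time $r$ are deformed by the flow between $r$ and $T$. We record their local spectrum by a microlocal defect measure in the sense of Tartar \cite{Tar} and G\'erard \cite{Ger}, which plays the role of a quadratic variation in space. That local anisotropy reveals a single deformation of a Gaussian field is known in statistics \cite{AC}. Here one observes only a superposition over all $r\leq T$.
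\item The local spectrum is itself a function as rough as $\omega_T$, so we can compute its covariation with $\omega_T$. This leads to transport equations along bicharacteristics, as in the short-wave stability theory of ideal fluids \cite{FV,LH}. The covariation acts on the deformation between $r$ and $T$ as a shear, of amplitude $S_r$.
\item The amplitude $S_r$ is strictly monotone in $r$ and is unchanged by that shear. Iterating the covariation therefore yields all the moments of the superposition with respect to $S_r$, and these moments separate the times $r$.
\end{itemize}

Two restrictions are needed by this argument. The spectrum of the noise must follow a power law, at least on average, and the initial datum must be smoother than the noise, so that it leaves no trace in the local spectrum. We do not treat noises of finite rank or general rough data, and our results do not exclude convergence to equilibrium in a weak topology.

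Section \ref{sec:notation} contains the notation and the facts on defect measures that we use. The hypotheses and the main statements are in Section \ref{sec:results}, and their proofs in Section \ref{sec:proofs}. Section \ref{sec:appl} deals with power-law noises and with the viscous equations. The well-posedness results are collected in Appendix \ref{app}.

\section{Notation}\label{sec:notation}

The torus $\T^2=(\R/2\pi\Z)^2$ carries the normalized Lebesgue measure $dx$, the unit circle $\Sone$ carries the arc length $d\xi$, and $\Sigma=\T^2\times\Sone$. We write $e_1,e_2$ for the canonical basis of $\R^2$. For $p,p'\in\R^2$ we set $p^\perp=(-p_2,p_1)$, $p\otimes p'=p\,p'^\top$ and $\jp p=(1+|p|^2)^{1/2}$.

The inner product and the norm of $L^2=L^2(\T^2;\mathbb C)$ are $\scal\cdot\cdot$ and $\|\cdot\|$. In terms of Fourier coefficients,
\[
\|v\|_\sigma^2=\sum_{k\in\Z^2}\jp k^{2\sigma}|\hat v(k)|^2,\qquad |v|_j=\sum_{k\in\Z^2}\jp k^{j}|\hat v(k)|.
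\]
The first norm defines $H^\sigma$, and $|v|_j\leq C\|v\|_\sigma$ if $\sigma>j+1$. Operators and pairings act on vectors and matrices entry by entry.

Vorticities, forces and noises are always real and have zero mean. The velocity associated with $\omega$ is $u=\nabla^\perp\Delta^{-1}\omega$. Its Jacobian matrix $(Du)_{ij}=\partial_ju_i$ has zero trace, and
\begin{equation}\label{biot}
\widehat{Du}(k)=\frac{k^\perp\otimes k}{|k|^2}\,\hat\omega(k),\qquad k\neq0.
\end{equation}
Laws of vorticities are regarded as Borel measures on $H^{-1}$. We set $\dtv(\pi,\pi')=\sup_\Gamma|\pi(\Gamma)-\pi'(\Gamma)|$, so that two probabilities are mutually singular if and only if their distance is $1$.

A \emph{symbol} is a finite sum $a(x,\xi)=\sum_i\varphi_i(x)\psi_i(\xi)$ with $\varphi_i\in C(\T^2)$ and $\psi_i\in C^\infty(\Sone)$. It defines a bounded operator on $L^2$ by
\[
\Op(a)v(x)=\sum_{k\neq0}a(x,k/|k|)\,\hat v(k)e^{ik\cdot x}.
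\]
If $a$ does not depend on $\xi$, then $\Op(a)$ is multiplication by $a$, up to an operator of rank at most one. Let $y_n$ and $z_n$ converge weakly to $0$ in $L^2$. A complex measure $\mu$ on $\Sigma$ is the \emph{defect measure} of $(y_n,z_n)$ if
\begin{equation}\label{defect}
\lim_{n\to\infty}\scal{\Op(a)y_n}{z_n}=\int_\Sigma a\,d\mu\qquad\text{for every symbol }a.
\end{equation}
We use the following two results of \cite{Tar,Ger}, in their periodic version.
\begin{enumerate}[({D}1)]
\item For all symbols $a,b$, the operators $\Op(a)\Op(b)-\Op(ab)$ and $\Op(a)^*-\Op(\bar a)$ are compact.
\item Every pair of weakly null sequences has a subsequence with a defect measure, whose total variation is at most $\sup_n\|y_n\|\sup_n\|z_n\|$.
\end{enumerate}
Let $\Exp$ be the countable set of symbols $e^{ik\cdot x}(\xi_1+i\xi_2)^j$, with $k\in\Z^2$ and $j\in\Z$. Its span is dense in $C^1(\Sigma)$. If the limit in \eqref{defect} exists for all $a\in\Exp$, then all the measures given by (D2) coincide, and the full sequence has a defect measure.

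\section{Assumptions and main results}\label{sec:results}

Let $(q_k)_{k\in\Z^2}$ be non-negative numbers with $q_0=0$ and $q_{-k}=q_k$. Let $Q$ be the corresponding Fourier multiplier, and let $W$ be a real Wiener process with covariance $Q$. We fix $\gamma\geq0$ and study the inviscid equation, with an additional force $f$:
\begin{equation}\label{euler}
d\omega+(u\cdot\nabla\omega+\gamma\omega)dt=f\,dt+dW,\qquad u=\nabla^\perp\Delta^{-1}\omega.
\end{equation}
The following conditions are in force throughout the paper.

\begin{hyp}\label{hyp}
There exist $h>2$ and $\kappa>0$ with these properties.
\begin{enumerate}[\rm(i)]
\item $\sup_k\jp k^{2h}q_k<\infty$, and $\sum_k\jp k^{2\sigma}q_k<\infty$ for every $\sigma<h$.
\item For every $\psi\in C^\infty(\Sone)$,
\[
\lim_{\eps\downarrow0}\,2\eps\sum_{k\neq0}\jp k^{2h-2\eps}q_k\,\psi(k/|k|)=\kappa\int_{\Sone}\psi\,d\xi.
\]
\end{enumerate}
\end{hyp}

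\begin{remark}
Hypotheses \ref{hyp} hold whenever $|k|^{2h+2}q_k\to\kappa$ as $|k|\to\infty$ (Proposition \ref{prop:power}). They do not require that every mode be forced.
\end{remark}

We set
\[
s=h+1,\qquad \HH=\bigcap_{\sigma<h}H^\sigma,
\]
and denote by $\Path$ the Polish space of continuous paths $[0,\infty)\to\HH$ which are real and have zero mean. Almost every path of $W$ belongs to $\Path$.

\begin{defn}
Let $W$ be a Wiener process with covariance $Q$ with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. Let $f$ be adapted, with continuous paths in $H^h$. A \emph{solution} to \eqref{euler} is an adapted process with paths in $\Path$ which satisfies the equation in its time-integrated form.
\end{defn}

\begin{proposition}\label{prop:wp}
For every $\mathcal F_0$-measurable $\omega_0\in\HH$, equation \eqref{euler} has a unique solution starting from $\omega_0$. If $f=0$, the solutions form a Markov process on $\HH$.
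\end{proposition}

This is proved in Appendix \ref{app}. When $f=0$ we write $P_T(\omega_0,\cdot)$ for the law of $\omega_T$.

To measure small scales, we fix $m$ with $\max\{2,h-1\}<m<h$ and put, for $n\geq0$,
\[
\eps_n=2^{-n}(h-m),\qquad \sigma_n=h-\eps_n,\qquad \Lambda_n=\sqrt{2\eps_n}\,(1-\Delta)^{\sigma_n/2}.
\]
Let $\XX$ be the Banach space of those $v\in\HH$ for which
\[
\xn v=\sup_{n\geq0}\|\Lambda_nv\|<\infty.
\]
Taking $n=0$ gives $\|v\|_m\leq C\xn v$. If $v\in\XX$, then $\Lambda_nv$ is bounded and each of its Fourier coefficients tends to zero, so it is weakly null. If $v\in H^h$, then $\|\Lambda_nv\|\to0$. For $v,w\in\XX$ we denote by $\mu[v,w]$ the defect measure of $(\Lambda_nv,\Lambda_nw)$, when it exists.

Now let $\omega\in\Path$ be any path. Its velocity is continuous in time with values in $C^2$. For $0\leq r\leq t$, let $Y_{r,t}(x)\in\R^2$ be the position at time $r$ of the particle which is at $x\in\R^2$ at time $t$. The map $Y_{r,t}$ preserves area and $Y_{r,t}-\mathrm{id}$ is periodic. The deformation gradient $F_{r,t}=(DY_{r,t})^{-1}$ has determinant one and solves
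\begin{equation}\label{eqF}
\partial_tF_{r,t}+u\cdot\nabla F_{r,t}=Du\,F_{r,t},\qquad F_{r,r}=I.
\end{equation}
Since $Y_{r,t}-\mathrm{id}$ solves a transport equation with source $-u$, and $F_{r,t}$ is the adjugate of $DY_{r,t}$, Proposition \ref{prop:transport} shows that $t\mapsto F_{r,t}$ is continuous in $\HH$. For $p\in\R^2\setminus\{0\}$ we define
\begin{align}
E_t(x,p)&=\kappa\int_0^te^{-2\gamma(t-r)}|F_{r,t}(x)^\top p|^{-2s}\,dr,\label{defE}\\
S_{r,t}(x,p)&=\kappa\int_r^t\frac{e^{-\gamma(t-\tau)}}{|F_{\tau,t}(x)^\top p|^{2}}\int_0^\tau\frac{e^{-2\gamma(\tau-\tau')}}{|F_{\tau',t}(x)^\top p|^{2s}}\,d\tau'\,d\tau,\label{defS}\\
N_{r,t}(x,p)&=S_{r,t}(x,p)\,(p^\perp\otimes p)F_{r,t}(x).\label{defN}
\end{align}
Both $E_t$ and $N_{r,t}$ are homogeneous of degree $-2s$ in $p$.

\begin{defn}\label{def:good}
We denote by $\Good$ the set of paths $\omega\in\Path$ such that:
\begin{enumerate}[(a)]
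\item $\sup_{t\leq T}\xn{\omega_t}<\infty$ for every $T>0$;
\item for every $a\in\Exp$, locally uniformly in $t\geq0$,
\[
\scal{\Op(a)\Lambda_n\omega_t}{\Lambda_n\omega_t}\longrightarrow\int_\Sigma aE_t\,dx\,d\xi;
\]
\item for every $a\in\Exp$ and every rational $r\geq0$, locally uniformly in $t\geq r$,
\[
\scal{\Op(a)\Lambda_nF_{r,t}}{\Lambda_n\omega_t}\longrightarrow\int_\Sigma aN_{r,t}\,dx\,d\xi.
\]
\end{enumerate}
\end{defn}

The matrix $F_{r,t}(x)$ depends continuously on $(\omega,r,t,x)$. Hence, for fixed $n$, the quantities in (a)--(c) are Borel in $\omega$ and continuous in $t$, and $\Good$ is a Borel set. All the probabilistic content of the argument is in the next statement.

\begin{thm}\label{thm:good}
If $\omega$ is a solution to \eqref{euler} with $\omega_0\in H^h$, then $\omega\in\Good$ almost surely.
\end{thm}

We shall prove that a path of $\Good$ is determined up to time $T$ by its value at time $T$. This gives our main result.

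\begin{thm}\label{thm:main}
There exist Borel maps $\mathsf T:H^{-1}\to[0,\infty)$ and $\mathsf R:H^{-1}\to\Path$, depending only on $h$, $\kappa$ and $\gamma$, with the following property. Every solution to \eqref{euler} with $\omega_0\in H^h$ satisfies, almost surely,
\[
\mathsf T(\omega_T)=T\qquad\text{and}\qquad\mathsf R(\omega_T)=(\omega_{t\wedge T})_{t\geq0}\qquad\text{for all }T\geq0.
\]
\end{thm}

\begin{corollary}\label{cor:main}
Let $f=0$.
\begin{enumerate}[\rm(i)]
\item The measures $P_T(\omega_0,\cdot)$, with $(T,\omega_0)\in[0,\infty)\times H^h$, are pairwise mutually singular.
\item For every bounded Borel function $\psi$ on $H^{-1}$ there is a bounded Borel function $\varphi$ such that $P_T\varphi=\psi$ on $H^h$ for all $T\geq0$.
\item Let $\pi$ be a probability measure such that
\begin{equation}\label{subinv}
\int_\HH P_t(\zeta,\cdot)\,\pi(d\zeta)\leq\pi\qquad\text{for all }t\geq0.
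\end{equation}
Then $\dtv(P_T(\omega_0,\cdot),\pi)=1$ for all $T\geq0$ and $\omega_0\in H^h$.
\end{enumerate}
\end{corollary}

\begin{remark}
\leavevmode
\begin{enumerate}[(i)]
\item Condition \eqref{subinv} holds for every invariant measure of every Markov extension of $P_t$ to a larger space, in particular for the measures constructed in \cite{BF}.
\item By part (ii), the function $P_T\varphi$ can be nowhere continuous along a line of trigonometric polynomials. No Bismut--Elworthy--Li formula can therefore hold for all bounded Borel $\varphi$, even in smooth directions.
\item If $f=0$, the equation expresses $W$ in terms of $\omega$. Up to null sets, the single random variable $\omega_T$ thus generates the same $\sigma$-algebra as $\omega_0$ and $(W_t)_{t\leq T}$.
\end{enumerate}
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A calculus for the small scales}

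Given a velocity field $u$, we define on $\Sigma$ the function and the vector field
\[
\beta(x,\xi)=\xi\cdot Du(x)\xi,\qquad La=u\cdot\nabla_xa-(Du^\top\xi)\cdot\nabla_\xi a,
\]
where $a$ is extended to be homogeneous of degree $0$ in $\xi$. For $a\in\Exp$, both $\beta$ and $La$ are symbols. We also set
\[
\mathcal C_ay=u\cdot\nabla(\Op(a)y)-\Op(a)(u\cdot\nabla y).
\]

\begin{lemma}\label{lem:comm}
Let $v,w,\omega\in\HH$, let $u$ be the velocity of $\omega$, and let $a\in\Exp$ and $y\in L^2$. With constants independent of $n$,
\begin{align}
\|\Lambda_n(vw)-v\Lambda_nw-w\Lambda_nv\|&\leq C\sqrt{\eps_n}\,\|v\|_m\|w\|_m,\label{leibniz}\\
\|\Lambda_n(u\cdot\nabla v)-u\cdot\nabla\Lambda_nv-\sigma_n\Op(\beta)\Lambda_nv\|&\leq C\sqrt{\eps_n}\,\|\omega\|_m\|v\|_m,\label{comm1}\\
\|\mathcal C_ay-\Op(La)y\|&\leq C_a\|\omega\|_m\|y\|_{-1}.\label{comm2}
\end{align}
\end{lemma}

\begin{proof}
Put $\sigma=\sigma_n\in(2,h)$. Each left-hand side is the norm of a bilinear expression. We bound its Fourier kernel and use $\ell^1*\ell^2\subset\ell^2$.

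If $|l|\leq|k|$, then both $|\jp{k+l}^\sigma-\jp k^\sigma|$ and $\jp l^\sigma$ are at most $C\jp k^{\sigma-1}\jp l$. By symmetry,
\[
|\jp{k+l}^\sigma-\jp k^\sigma-\jp l^\sigma|\leq C\big(\jp k^{\sigma-1}\jp l+\jp k\jp l^{\sigma-1}\big).
\]
The left-hand side of \eqref{leibniz} is thus at most $C\sqrt{\eps_n}(\|v\|_{\sigma-1}|w|_1+|v|_1\|w\|_{\sigma-1})$. This suffices, because $m>\max\{2,\sigma-1\}$.

In \eqref{comm1}, let $k$ be the frequency of $v$ and $l$ that of $u$. The frequency $k=0$ does not contribute. For $k\neq0$ the product $\sqrt{2\eps_n}\,i(k\cdot\hat u(l))\hat v(k)$ is multiplied by
\[
K(k,l)=\jp{k+l}^\sigma-\jp k^\sigma-\sigma\jp k^\sigma\frac{k\cdot l}{|k|^2}.
\]
Taylor's formula and the identity $|k|^{-2}-\jp k^{-2}=|k|^{-2}\jp k^{-2}$ give
\[
|K(k,l)|\leq C\big(\jp k^{\sigma-2}\jp l^2+\jp l^\sigma\big).
\]
We obtain the bound $C\sqrt{\eps_n}(|u|_2\|v\|_{\sigma-1}+\|u\|_\sigma|v|_1)$, and $|u|_2+\|u\|_\sigma\leq C\|\omega\|_m$.

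For \eqref{comm2}, write $a=\varphi(x)\psi(\xi)$. Extend $\psi$ with degree $0$ and set $\psi(0)=0$. Then
\[
\mathcal C_ay-\Op(La)y=-\varphi\sum_{k\neq0}\sum_lK'(k,l)\,i(k\cdot\hat u(l))\hat y(k)e^{i(k+l)\cdot x},
\]
where $K'(k,l)=\psi(k+l)-\psi(k)-\nabla\psi(k)\cdot l$. We have $|K'(k,l)|\leq C|l|^2/|k|^2$. This follows from Taylor's formula if $|l|\leq|k|/2$, and from the bound $C(1+|l|/|k|)$ otherwise. The norm is therefore at most $C|u|_2\|y\|_{-1}$.
\end{proof}

By \eqref{leibniz},
\begin{equation}\label{tame}
\xn{vw}\leq C\big(\|v\|_m\xn w+\|w\|_m\xn v\big),
\end{equation}
so $\XX$ is a Banach algebra once its norm is multiplied by a constant. The next lemma says that taking the defect measure against a fixed function is a local derivation of this algebra.

\begin{lemma}\label{lem:deriv}
Fix $w\in\XX$. Let $\mathcal A$ be the set of $v\in\XX$ for which $\partial v:=\mu[v,w]$ exists.
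\begin{enumerate}[\rm(i)]
\item $\mathcal A$ is a closed subalgebra of $\XX$ containing the constants. The map $\partial$ is linear and bounded for the total variation norm, and $\partial(vv')=v\,\partial v'+v'\,\partial v$.
\item Let $\lambda\in\R$. If $v\in\mathcal A$ is strictly positive, then $v^\lambda\in\mathcal A$ and $\partial(v^\lambda)=\lambda v^{\lambda-1}\partial v$. The map $v\mapsto v^\lambda$ is continuous in $\XX$ on the set of such functions.
\item Let $v\in\mathcal A$, and let $\tilde v,\tilde w\in\XX$ be such that $\mu[\tilde v,\tilde w]$ exists. If $v=\tilde v$ and $w=\tilde w$ on an open set $O$, then $\mu[v,w]=\mu[\tilde v,\tilde w]$ on $O\times\Sone$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Boundedness follows from (D2). If $v_j\in\mathcal A$ and $v_j\to v$ in $\XX$, then the measures $\partial v_j$ converge in total variation, and $\Lambda_nv_j\to\Lambda_nv$ uniformly in $n$. Hence $v\in\mathcal A$. Since $\|\Lambda_n1\|\to0$, we have $\partial1=0$. Compact operators send weakly null sequences to null sequences, so \eqref{leibniz} and (D1) give
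\[
\scal{\Op(a)\Lambda_n(vv')}{\Lambda_nw}=\scal{\Op(av)\Lambda_nv'}{\Lambda_nw}+\scal{\Op(av')\Lambda_nv}{\Lambda_nw}+o(1).
\]
This proves that $vv'\in\mathcal A$, together with the product rule.

(ii) In the Banach algebra $H^m$ the trigonometric polynomials are dense and $\|e^{ik\cdot x}\|_m$ grows polynomially. Its characters are therefore the point evaluations, and $\|z^j\|_m^{1/j}\to\|z\|_\infty$ for $z\in H^m$. If $z\in\XX$, then $\xn{z^{2j}}\leq C\|z^j\|_m\xn{z^j}$ by \eqref{tame}. Taking $j$-th roots, we see that the spectral radius of $z$ in $\XX$ is at most $\|z\|_\infty$.

Write $v=c(1-z)$ with $c=\max v$, so that $\|z\|_\infty<1$. Some power of $z$ has algebra norm less than one, and this remains true in a neighbourhood of $z$. The binomial series of $(1-z)^\lambda$ thus converges in $\XX$, uniformly near $z$. The claims follow from (i), by applying $\partial$ term by term.

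(iii) Let $\chi\in C_c^\infty(O)$ be real. Since $\chi(v-\tilde v)=0$ and $\|\Lambda_n\chi\|\to0$, estimate \eqref{leibniz} gives $\|\chi\Lambda_n(v-\tilde v)\|\to0$. The same holds for $w-\tilde w$. By (D1), the integral of $\chi^2a$ with respect to $\mu[v,w]$ is the limit of $\scal{\Op(a)\chi\Lambda_nv}{\chi\Lambda_nw}$. It is therefore unchanged when $v,w$ are replaced by $\tilde v,\tilde w$.
\end{proof}

Let $\omega\in\Path$ and $y_n=\Lambda_n\omega$. Suppose that the matrix field $V$ is continuous in time with values in $\HH$ and solves
\begin{equation}\label{eqV}
\partial_tV+u\cdot\nabla V=Du\,V+g.
\end{equation}
By \eqref{biot}, we have $(\Lambda_nDu)V=\Op((\xi^\perp\otimes\xi)V)y_n$. So \eqref{leibniz} and \eqref{comm1} show that $V_n=\Lambda_nV$ solves
\begin{equation}\label{eqVn}
\partial_tV_n+u\cdot\nabla V_n=-\sigma_n\Op(\beta)V_n+Du\,V_n+\Op\big((\xi^\perp\otimes\xi)V\big)y_n+\Lambda_ng+R_n,
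\end{equation}
where $\|R_n\|\leq C\sqrt{\eps_n}\,\|\omega\|_m\|V\|_m$.

\begin{lemma}\label{lem:F}
Let $\omega\in\Path$ satisfy condition {\rm(a)} of Definition \ref{def:good}. For every $T>0$ there is a constant $C$ such that
\[
\xn{F_{r,t}-F_{r',t}}\leq C(r'-r),\qquad 0\leq r\leq r'\leq t\leq T.
\]
\end{lemma}

\begin{proof}
Transport by $u$ preserves the $L^2$ norm. For $t\leq T$, the norm of the right-hand side of \eqref{eqVn} is at most $C(\|\Lambda_nV\|+\|\Lambda_0V\|)+\xn g$. Gronwall's lemma, applied to $\|\Lambda_nV\|+\|\Lambda_0V\|$, yields
\[
\xn{V(t)}\leq C\Big(\xn{V(t_0)}+\int_{t_0}^t\xn{g(\tau)}\,d\tau\Big),\qquad t_0\leq t\leq T.
\]
With $V=F_{r,\cdot}-I$, $g=Du$ and $t_0=r$, this gives $\xn{F_{r,r'}-I}\leq C(r'-r)$. We then apply it with $V=F_{r,\cdot}-F_{r',\cdot}$, $g=0$ and $t_0=r'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:good}}

Let $\omega$ be a solution with $\omega_0\in H^h$. By \eqref{comm1}, the process $y_n=\Lambda_n\omega$, which is continuous in $L^2$, solves
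\begin{equation}\label{eqyn}
dy_n+u\cdot\nabla y_n\,dt=b_n\,dt+\Lambda_ndW,\qquad b_n=-\sigma_n\Op(\beta)y_n-\gamma y_n+\rho_n,
\end{equation}
where
\[
\|\rho_n\|\leq C\sqrt{\eps_n}\,(\|\omega\|_m^2+\|f\|_h),\qquad \|y_n(0)\|\leq\sqrt{2\eps_n}\,\|\omega_0\|_h.
\]
We divide the proof into five steps.

\medskip\noindent\textbf{Step 1. It\^o's formula.}
Let $z$ be adapted and continuous in $L^2$, and suppose that
\[
dz+u\cdot\nabla z\,dt=b\,dt+c\,\Lambda_ndW,
\]
where $b$ is locally bounded in $L^2$ and $c\in\{0,1\}$. Let $a=\varphi\psi\in\Exp$ and $A=\Op(a)$. Then
\begin{equation}\label{ito}
\begin{aligned}
d\scal{Az}{y_n}={}&\big(\scal{\mathcal C_az}{y_n}+\scal{Ab}{y_n}+\scal{Az}{b_n}+c\,\mathrm{tr}_n(a)\big)dt\\
&+\scal{Az}{\Lambda_ndW}+c\,\scal{\Lambda_ndW}{A^*y_n},
\end{aligned}
\end{equation}
with
\[
\mathrm{tr}_n(a)=\operatorname{Trace}(A\Lambda_n^2Q)=2\eps_n\sum_{k\neq0}\jp k^{2\sigma_n}q_k\,\psi(k/|k|)\int_{\T^2}\varphi\,dx.
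\]
To see this, apply It\^o's formula to $\scal{AJz}{Jy_n}$, where $J$ is a spatial mollifier, and use the antisymmetry of $u\cdot\nabla$. As $J$ tends to the identity, its commutator with $u\cdot\nabla$ is bounded on $L^2$ and tends strongly to zero, by Friedrichs' lemma. The operator $\mathcal C_a$ is bounded on $L^2$ by \eqref{comm2}. We may therefore pass to the limit, and \eqref{ito} follows. By Hypotheses \ref{hyp}(ii),
\begin{equation}\label{trace}
\lim_{n\to\infty}\mathrm{tr}_n(a)=\kappa\int_\Sigma a\,dx\,d\xi.
\end{equation}

\medskip\noindent\textbf{Step 2. The stochastic integrals vanish.}
By Hypotheses \ref{hyp}(i), the operator norm of $\Lambda_n^2Q$ is at most $C\eps_n$. Let $\vartheta$ be a stopping time, and let $g_n$ be predictable processes with $\sup_n\mathbb E\int_0^\vartheta\|g_n\|^2dt<\infty$. Doob's inequality gives
\[
\mathbb E\sup_{t\leq\vartheta}\Big|\int_0^t\scal{g_n}{\Lambda_ndW}\Big|^2\leq C\eps_n.
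\]
Since $\sum_n\eps_n<\infty$, these suprema tend to zero almost surely.

If instead $\sup_n\|g_n(t)\|$ is almost surely locally bounded in $t$, we stop when $\int_0^t\sup_n\|g_n\|^2d\tau$ reaches a large level. It follows that the stochastic integrals tend to zero locally uniformly in $t$, almost surely.

\medskip\noindent\textbf{Step 3. Condition (a).}
For $R>0$, let $\vartheta$ be the first time at which
\[
t+\|\omega_0\|_h+\|\omega_t\|_m+\|f_t\|_h\geq R.
\]
We use \eqref{ito} with $a=1$ and $z=y_n$, noting that $\mathcal C_1=0$ and that $y_n$ has zero mean. On $\{\vartheta>0\}$ we obtain
\begin{equation}\label{energy}
\|y_n(t)\|^2\leq C_R+C_R\int_0^t\|y_n\|^2d\tau+2\int_0^t\scal{y_n}{\Lambda_ndW},\qquad t\leq\vartheta,
\end{equation}
where $C_R$ is deterministic and independent of $n$. Localizing the stochastic integral, taking expectations and using Gronwall's lemma, we find $\sup_n\mathbb E\int_0^\vartheta\|y_n\|^2dt<\infty$.

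By Step 2, the last term of \eqref{energy} is then almost surely bounded in $n$ and $t\leq\vartheta$. Gronwall's lemma, now applied path by path, bounds $\|y_n(t)\|$ uniformly in $n$ and $t\leq\vartheta$. Since $\vartheta\to\infty$ as $R\to\infty$, condition (a) holds almost surely. By Lemma \ref{lem:F} with $r'=t$, the norm $\xn{F_{r,t}}$ is locally bounded as well.

\medskip\noindent\textbf{Step 4. The limit equations.}
For $a\in\Exp$ and rational $r\geq0$, we use \eqref{ito} twice. First we take $z=y_n$ and $c=1$. Then, for $t\geq r$, we take $c=0$ and let $z$ be an entry of $\Lambda_nF_{r,t}$, whose equation is \eqref{eqVn} with $g=0$. By Steps 2 and 3, all the resulting stochastic integrals tend to zero locally uniformly, outside a single null set. We fix a sample point outside this set at which (a) holds, and a rational $r$.

Each of the pairings in conditions (b) and (c) is now the sum of two functions of $t$. The first is locally Lipschitz, uniformly in $n$, and the second tends to zero locally uniformly. The initial values tend to zero, because $\|y_n(0)\|\to0$ and $\|\Lambda_nI\|\to0$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which these pairings converge locally uniformly, for all $a\in\Exp$.

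Along this subsequence, $(y_n(t),y_n(t))$ has a defect measure $\mu_t$ for every $t\geq0$, and $(\Lambda_nF_{r,t},y_n(t))$ has a matrix-valued defect measure $\mu_t'$ for every $t\geq r$. Both are locally bounded and weakly continuous in $t$. We pass to the limit in \eqref{ito} by dominated convergence, using \eqref{comm2}, \eqref{trace}, (D1) and the bound $\|\Lambda_nv\|_{-1}\leq\sqrt{2\eps_n}\|v\|_m$. With the abbreviation $L_ha=La-2h\beta a$, the result is
\begin{align}
\int_\Sigma a\,d\mu_t&=\int_0^t\Big(\int_\Sigma(L_ha-2\gamma a)\,d\mu_\tau+\kappa\int_\Sigma a\,dx\,d\xi\Big)d\tau,\label{weak1}\\
\int_\Sigma a\,d\mu'_t&=\int_r^t\Big(\int_\Sigma(L_ha-\gamma a+aDu)\,d\mu'_\tau+\int_\Sigma a\,(\xi^\perp\otimes\xi)F_{r,\tau}\,d\mu_\tau\Big)d\tau.\label{weak2}
\end{align}
By density, these identities hold for all $a\in C^1(\Sigma)$.

\medskip\noindent\textbf{Step 5. Identification of the limits.}
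Equation \eqref{weak1} has at most one locally bounded, weakly continuous solution, and so has \eqref{weak2} once $\mu$ is given. Indeed, the difference of two solutions solves a homogeneous equation with test operator $a\mapsto La+aB$. Here the scalar or matrix function $B$ and the coefficients of $L$ are continuous in time with values in $C^1(\Sigma)$. The equation extends to test functions of class $C^1$ in $(\tau,x,\xi)$, with the additional term $\partial_\tau a$; in the matrix case we take them to be row vectors. The method of characteristics solves $\partial_\tau a+La+aB=0$ with any $C^1$ final value, so the difference vanishes.

It remains to check that $E_t\,dx\,d\xi$ and $N_{r,t}\,dx\,d\xi$ are solutions. Let
\[
\mathsf D=\partial_t+u\cdot\nabla_x-(Du^\top p)\cdot\nabla_p.
\]
By \eqref{eqF}, $\mathsf D(F_{\tau,t}^\top p)=0$ for every $\tau\leq t$. Since $Du$ has zero trace, $\mathsf Dp^\perp=Du\,p^\perp$. Definitions \eqref{defE} and \eqref{defS} give
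\begin{equation}\label{DE}
\mathsf DE=-2\gamma E+\kappa|p|^{-2s},\qquad \mathsf DS=-\gamma S+|p|^{-2}E.
\end{equation}
As $N=S\,p^\perp\otimes(F_{r,t}^\top p)$, we deduce
\begin{equation}\label{DN}
\mathsf DN=(Du-\gamma)N+|p|^{-2}E\,(p^\perp\otimes p)F_{r,t}.
\end{equation}
Moreover $E_0=0$ and $N_{r,r}=0$.

Let $\Phi(t,x,p)$ be of class $C^1$ and homogeneous of degree $-2s$ in $p$, as $E$ and $N$ are. Euler's identity shows that on $\Sigma$
\[
\mathsf D\Phi=\partial_t\Phi+L(\Phi|_\Sigma)+2s\beta\Phi.
\]
The angular component of $L$ is $-\xi\cdot Du\,\xi^\perp$. Its angular derivative is $\beta-\xi^\perp\cdot Du\,\xi^\perp=2\beta$, so $L$ has divergence $2\beta$ on $\Sigma$. Integrating by parts and recalling that $s=h+1$, we get
\[
\frac d{dt}\int_\Sigma a\,\Phi\,dx\,d\xi=\int_\Sigma\big((L_ha)\Phi+a\,\mathsf D\Phi\big)dx\,d\xi.
\]
Together with \eqref{DE} and \eqref{DN}, this shows that $E$ and $N$ solve \eqref{weak1} and \eqref{weak2}. The limits in Step 4 thus do not depend on the subsequence, and conditions (b) and (c) follow.\qed

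\subsection{Proof of Theorem \ref{thm:main}}

The remaining argument is deterministic. A tilde marks the objects associated with a second path $\tilde\omega$.

\begin{proposition}\label{prop:inj}
Let $\omega,\tilde\omega\in\Good$ and $T,\tilde T\geq0$. Suppose that $\omega_T=\tilde\omega_{\tilde T}$ on a non-empty open set $O\subset\T^2$. Then $T=\tilde T$, and
\[
F_{r,T}F_{r,T}^\top=\tilde F_{r,T}\tilde F_{r,T}^\top\quad\text{on }O,\qquad 0\leq r\leq T.
\]
If $O=\T^2$, then $\omega_r=\tilde\omega_r$ for all $r\in[0,T]$.
\end{proposition}

\begin{proof}
By conditions (a) and (b), $\mu[\omega_T,\omega_T]=E_T\,dx\,d\xi$. Lemma \ref{lem:deriv}(iii), continuity and homogeneity give
\begin{equation}\label{sameE}
E_T=\tilde E_{\tilde T}\quad\text{on }O\times(\R^2\setminus\{0\}).
\end{equation}
Since $E_0=0$ and $E_T>0$ for $T>0$, the two times are both zero or both positive. In the first case there is nothing more to prove, so we assume the second.

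\medskip\noindent\textbf{Step 1. The shear derivation.}
We apply Lemma \ref{lem:deriv} with $w=\omega_T$. Call a family $(v_r)_{r\in[0,T]}$ \emph{regular} if $r\mapsto v_r$ is continuous with values in $\mathcal A$, and $\partial v_r$ has a density with respect to $dx\,d\xi$ which is continuous in $(r,x,\xi)$. We denote by $\delta v_r(x)$ the value of this density at $(x,e_1)$.

By Lemma \ref{lem:deriv}, regularity is preserved by sums, by products, by multiplication with continuous functions of $r$, and by real powers of strictly positive families. The operation $\delta$ obeys the product rule and the chain rule for powers. Since $\mathcal A$ is closed and $\partial$ is bounded, regularity is also preserved by integration over $[0,r]$, $[r,T]$ or $[0,T]$, and $\delta$ commutes with these integrals.

Write $F_r=F_{r,T}$ and $S_r=S_{r,T}(\cdot,e_1)$. By condition (c) and Lemma \ref{lem:F}, we have $\partial F_r=N_{r,T}\,dx\,d\xi$ for rational $r$, and then for all $r\in[0,T]$ by continuity. So the entries of $F_r$ are regular, and
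\[
\delta F_r=S_r\,(e_2\otimes e_1)F_r.
\]
In terms of the rows $\mathsf a_r=F_r^\top e_1$ and $\mathsf b_r=F_r^\top e_2$, this reads
\begin{equation}\label{shear}
\delta\mathsf a_r=0,\qquad \delta\mathsf b_r=S_r\,\mathsf a_r.
\end{equation}
By \eqref{defS}, $S_r$ is obtained from the strictly positive family $|\mathsf a_r|^2$ by the operations listed above. Hence it is regular, and
\begin{equation}\label{deltaS}
\delta S_r=0.
\end{equation}

\medskip\noindent\textbf{Step 2. The moments.}
The vectors $\mathsf a_r$ and $\mathsf b_r$ are linearly independent at every point. For $\theta\in\R$ and $j\geq0$ we set
\[
\phi_r(\theta)=|\theta\mathsf a_r+\mathsf b_r|^{-2s},\qquad M_j(\theta)=\kappa\int_0^Te^{-2\gamma(T-r)}S_r^j\,\phi_r(\theta)\,dr.
\]
These are functions of $x$. By \eqref{shear}, $\delta\phi_r(\theta)=S_r\,\partial_\theta\phi_r(\theta)$. Together with \eqref{deltaS}, this gives $M_j(\theta)\in\mathcal A$ and $\delta M_j(\theta)=\partial_\theta M_{j+1}(\theta)$. As $M_{j+1}(\theta)\to0$ for $\theta\to\infty$, we obtain, at every point $x$,
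\begin{equation}\label{recursion}
M_0(\theta)=E_T(\cdot,(\theta,1)),\qquad M_{j+1}(\theta)=-\int_\theta^\infty\delta M_j(\theta')\,d\theta'.
\end{equation}
The same construction applies to $(\tilde\omega,\tilde T)$. By \eqref{sameE}, $M_0(\theta)=\tilde M_0(\theta)$ on $O$ for all $\theta$. If $M_j(\theta)=\tilde M_j(\theta)$ on $O$, then Lemma \ref{lem:deriv}(iii) shows that $\mu[M_j(\theta),\omega_T]$ and $\mu[\tilde M_j(\theta),\tilde\omega_{\tilde T}]$ agree over $O$. So do their continuous densities at $\xi=e_1$. By \eqref{recursion} and induction,
\begin{equation}\label{sameM}
M_j(\theta)=\tilde M_j(\theta)\quad\text{on }O,\qquad j\geq0,\ \theta\in\R.
\end{equation}

\medskip\noindent\textbf{Step 3. Separation of the times.}
Fix $x\in O$. By \eqref{defS}, the function $r\mapsto S_r$ is of class $C^1$, with $S_T=0$ and $\dot S_r<0$ for $r\in(0,T]$. Consider the image of the measure $\kappa e^{-2\gamma(T-r)}\phi_r(\theta)\,dr$ under this function. It has support $[0,S_0]$ and moments $M_j(\theta)$. On $[0,S_0)$ it has a continuous density, whose value at the point $S_r$ is
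\[
c_r\,\phi_r(\theta),\qquad c_r=\frac{\kappa e^{-2\gamma(T-r)}}{|\dot S_r|}.
\]
A compactly supported measure is determined by its moments. By \eqref{sameM}, the measures of the two paths coincide, and in particular $S_0=\tilde S_0$. The relation $\tilde S_{\ell(r)}=S_r$ then defines an increasing $C^1$ bijection $\ell:(0,T]\to(0,\tilde T]$, and
\begin{equation}\label{samedensity}
c_r\,\phi_r(\theta)=\tilde c_{\ell(r)}\,\tilde\phi_{\ell(r)}(\theta),\qquad r\in(0,T],\ \theta\in\R.
\end{equation}

Let $G_r=F_rF_r^\top$. The function $\phi_r(\theta)^{-1/s}$ is the quadratic form of $G_r$ evaluated at $(\theta,1)$. Raising \eqref{samedensity} to the power $-1/s$ and comparing coefficients, we find
\[
c_r^{-1/s}\,G_r=\tilde c_{\ell(r)}^{\,-1/s}\,\tilde G_{\ell(r)}.
\]
Both $G_r$ and $\tilde G_{\ell(r)}$ have determinant one, so $c_r=\tilde c_{\ell(r)}$ and $G_r=\tilde G_{\ell(r)}$. By the chain rule, the first equality means that
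\[
e^{-2\gamma(T-r)}=e^{-2\gamma(\tilde T-\ell(r))}\,\ell'(r).
\]
Integrating over $[r,T]$, we get
\[
\int_0^{T-r}e^{-2\gamma\tau}d\tau=\int_0^{\tilde T-\ell(r)}e^{-2\gamma\tau}d\tau,
\]
that is, $T-r=\tilde T-\ell(r)$. Letting $r\downarrow0$ gives $T=\tilde T$, and then $\ell(r)=r$. Hence $G_r=\tilde G_r$ on $O$ for $r\in(0,T]$, and for $r=0$ by continuity.

\medskip\noindent\textbf{Step 4. Recovery of the flow.}
Let $O=\T^2$ and $Y_r=Y_{r,T}$. Write $\tilde Y_r\circ Y_r^{-1}=\mathrm{id}+\eta$, with $\eta$ periodic. The differential of this map is $(\tilde F_r^{-1}F_r)\circ Y_r^{-1}$, which is orthogonal because $G_r=\tilde G_r$. In the Frobenius norm,
\[
2=|I+D\eta|^2=2+2\operatorname{div}\eta+|D\eta|^2.
\]
Integration over $\T^2$ gives $D\eta=0$, so $\tilde Y_r-Y_r$ is a constant vector. Since $Y_\tau$ preserves area and $u_\tau$ has zero mean,
\[
\int_{\T^2}(Y_r-\mathrm{id})\,dx=-\int_r^T\int_{\T^2}u_\tau\circ Y_\tau\,dx\,d\tau=0.
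\]
The same holds for $\tilde Y_r$, so the constant vanishes. Thus $Y_r=\tilde Y_r$ for all $r$. Finally $u_r=(\partial_rY_r)\circ Y_r^{-1}=\tilde u_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On the standard Borel space $[0,\infty)\times\Good$, consider the Borel maps
\[
\Xi(T,\omega)=\omega_T\in H^{-1},\qquad \Theta(T,\omega)=(T,\omega_{\cdot\wedge T})\in[0,\infty)\times\Path.
\]
By Proposition \ref{prop:inj}, $\Theta$ is constant on the fibres of $\Xi$. If $\Gamma$ is a Borel set, then $\Xi(\Theta^{-1}\Gamma)$ and $\Xi(\Theta^{-1}\Gamma^c)$ are therefore disjoint analytic sets. By Lusin's separation theorem \cite[Theorem 14.7]{Kec}, some Borel set $\Gamma'$ contains the first and misses the second. This means that $\Theta^{-1}\Gamma=\Xi^{-1}\Gamma'$.

So $\Theta$ is measurable with respect to the $\sigma$-algebra generated by $\Xi$. By the Doob--Dynkin lemma, $\Theta=(\mathsf T,\mathsf R)\circ\Xi$ for some Borel maps $\mathsf T$ and $\mathsf R$. Once $m$ is chosen as a function of $h$, the set $\Good$ depends only on $h$, $\kappa$ and $\gamma$. We conclude by Theorem \ref{thm:good}.
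\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\mathsf R_0(\zeta)$ be the initial value of the path $\mathsf R(\zeta)$. The measure $P_T(\omega_0,\cdot)$ is carried by $\{\mathsf T=T,\ \mathsf R_0=\omega_0\}$, and these sets are disjoint. This proves (i). For (ii), take $\varphi=\psi\circ\mathsf R_0$.

For (iii), let $\lambda$ be the largest measure dominated by both $P_T(\omega_0,\cdot)$ and $\pi$, and let $c$ be its mass. It is carried by $\HH$. By the Markov property and \eqref{subinv}, the measure $\lambda P_t$ is dominated by both $P_{T+t}(\omega_0,\cdot)$ and $\pi$, and its mass is still $c$. Hence $\pi(\mathsf T=T+t)\geq c$ for every $t\geq0$, which forces $c=0$.
\end{proof}

\section{Applications to power-law noises and viscous fluids}\label{sec:appl}

\subsection{Noises with a power-law spectrum}

The next statement covers the covariances $(-\Delta)^{-h-1}$ and $(1-\Delta)^{-h-1}$, restricted to functions with zero mean.

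\begin{proposition}\label{prop:power}
Let $h>2$. If $|k|^{2h+2}q_k\to\kappa>0$ as $|k|\to\infty$, then Hypotheses \ref{hyp} hold.
\end{proposition}

\begin{proof}
Condition (i) is clear. For $\psi\in C^\infty(\Sone)$ and $\eps\in(0,1)$, the gradient of $|p|^{-2-2\eps}\psi(p/|p|)$ is $O(|p|^{-3})$ on $\{|p|\geq1\}$, uniformly in $\eps$. Comparison with an integral gives
\[
\sum_{k\neq0}|k|^{-2-2\eps}\psi(k/|k|)=\frac1{2\eps}\int_{\Sone}\psi\,d\xi+O(1).
\]
Moreover $\jp k^{2h-2\eps}q_k=(\kappa+o(1))|k|^{-2-2\eps}$ as $|k|\to\infty$, uniformly in $\eps$. Any finite set of frequencies contributes $O(\eps)$ to the expression in condition (ii), which follows.
\end{proof}

\subsection{The Navier--Stokes equations with fractional viscosity}

Fix $\alpha\in(0,1]$ and $\sigma\in(2,h)$. By Proposition \ref{prop:pathwise}, for every $\nu\geq0$ equation \eqref{intro_eq} defines a Markov process on $H^{\sigma-1}$. Its transition probabilities are $P^\nu_T(\omega_0,\cdot)$, and $P_T^0=P_T$ on $\HH$.

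\begin{thm}\label{thm:viscous}
Assume in addition that $q_k\geq c|k|^{-2h-2}$ for some $c>0$ and all $k\neq0$. Let $T>0$.
\begin{enumerate}[\rm(i)]
\item If $\nu>0$, the measures $P_T^\nu(\omega_0,\cdot)$, with $\omega_0\in H^{\sigma-1}$, are equivalent. They depend continuously on $\omega_0$ in total variation, even for the norm of $H^{-1}$.
\item If $\omega_0,\tilde\omega_0\in H^h$ are distinct, then
\[
\lim_{\nu\downarrow0}\dtv\big(P_T^\nu(\omega_0,\cdot),P_T^\nu(\tilde\omega_0,\cdot)\big)=1.
\]
\end{enumerate}
In particular, $P_T^\nu$ is strong Feller on $H^{\sigma-1}$ if and only if $\nu>0$.
\end{thm}

The proof of (i) combines known devices: a feedback on the low modes \cite{GMR}, a coupling by change of measure \cite{Wang}, and frequency cut-offs which increase on dyadic time intervals, as in \cite{LR}.

\begin{proof}
(i) Let $\omega$ be the solution starting from $\omega_0$, and put $\mathcal V=\int_0^T\|Du\|_\infty dt$, which is finite almost surely. For $j\geq0$ set
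\[
t_j=T(1-2^{-j}),\qquad K_j=(4^j/\nu)^{1/(2\alpha)},
\]
and let $\Pi_K$ be the projection on the frequencies $|k|\leq K$. Using Proposition \ref{prop:pathwise} on each interval $[t_j,t_{j+1}]$, we construct on $[0,T)$ the adapted solution $\tilde\omega$ which starts from $\tilde\omega_0$ and is driven by $W$ and by the additional force
\[
g_t=-4^j\,\Pi_{K_j}(\tilde\omega_t-\omega_t),\qquad t\in[t_j,t_{j+1}).
\]
Since $\nu|k|^{2\alpha}\geq4^j$ for $|k|>K_j$, the difference of the velocities $w=\tilde u-u$ satisfies
\[
\frac12\frac d{dt}\|w\|^2\leq(\|Du\|_\infty-4^j)\|w\|^2\qquad\text{on }[t_j,t_{j+1}).
\]
On this interval we therefore have
\[
\|w_t\|\leq e^{\mathcal V}e^{-T(2^j-1)/2}\|w_0\|,\qquad \|Q^{-1/2}g_t\|\leq C\,4^jK_j^{h+2}\|w_t\|.
\]
The numbers $K_j$ grow only geometrically, so
\begin{equation}\label{cost}
\int_0^T\|Q^{-1/2}g_t\|^2dt\leq Ce^{2\mathcal V}\|w_0\|^2,
\end{equation}
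with a deterministic constant $C$.

By Hypotheses \ref{hyp}(i), $W'=W+\int_0^\cdot g\,dt$ is then continuous in $\HH$ on the closed interval $[0,T]$. By uniqueness, the pathwise solution to \eqref{intro_eq} with datum $\tilde\omega_0$ and noise $W'$ equals $\tilde\omega$ on $[0,T)$. Since $w_t\to0$ as $t\uparrow T$, its value at time $T$ is $\omega_T$.

Let $W^R$ be defined as $W'$, but with $g$ switched off when $\int_0^t\|Q^{-1/2}g\|^2d\tau$ reaches $R$. By Girsanov's theorem and Pinsker's inequality, the laws of $W^R$ and $W$ are equivalent, and their distance is at most $\sqrt R/2$. By \eqref{cost}, almost surely $W^R=W'$ for large $R$. So the law of $W'$ is absolutely continuous with respect to that of $W$, and
\[
P_T^\nu(\omega_0,\cdot)\ll P_T^\nu(\tilde\omega_0,\cdot).
\]
Equivalence follows by symmetry. Moreover,
\[
\dtv\big(P_T^\nu(\omega_0,\cdot),P_T^\nu(\tilde\omega_0,\cdot)\big)\leq\frac{\sqrt R}2+\mathbb P\big(Ce^{2\mathcal V}\|w_0\|^2\geq R\big).
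\]
The variable $\mathcal V$ does not depend on $\tilde\omega_0$. We let first $\|\tilde\omega_0-\omega_0\|_{-1}\to0$ and then $R\to0$.

(ii) Let $u^\nu$ and $u$ be the viscous and the inviscid velocities with the same datum and the same noise. Their difference $w$ satisfies
\[
\frac12\frac d{dt}\|w\|^2\leq\|Du\|_\infty\|w\|^2+\nu\|u\|_{2\alpha}\|w\|,\qquad w_0=0.
\]
Hence $P_T^\nu(\omega_0,\cdot)$ converges weakly on $H^{-1}$ to $P_T(\omega_0,\cdot)$, and likewise for $\tilde\omega_0$. The distance $\dtv$ is lower semicontinuous under weak convergence, so (ii) follows from Corollary \ref{cor:main}(i).

The last assertion follows from (i) and Corollary \ref{cor:main}(ii).
\end{proof}

\begin{remark}
By Theorem \ref{thm:viscous}(ii), the time needed to forget a smooth datum in total variation diverges as $\nu\downarrow0$. This is so however strong the fixed friction $\gamma$ may be.
\end{remark}

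\appendix
\section{Well-posedness}\label{app}

We recall the classical results that we need. We then show that the inviscid solution is as regular as the noise.

\subsection{Linear transport equations}

The following is the periodic version of \cite[Theorems 3.14 and 3.19]{BCD}.

\begin{proposition}\label{prop:transport}
Let $\sigma>2$, let $u,g\in C([0,T];H^\sigma)$ with $\operatorname{div}u=0$, and let $r\in[0,T]$. For every prescribed value $v_r\in H^\sigma$, the equation $\partial_tv+u\cdot\nabla v=g$ has a unique solution in $C([0,T];H^\sigma)$. It satisfies
\[
\sup_{t\leq T}\|v_t\|_\sigma\leq C\Big(\|v_r\|_\sigma+\int_0^T\|g\|_\sigma dt\Big),
\]
where $C$ depends only on $\sigma$ and $\int_0^T\|u\|_\sigma dt$.
\end{proposition}

\subsection{Pathwise solutions}

Equations with additive noise can be solved path by path, at the cost of one derivative.

\begin{proposition}\label{prop:pathwise}
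Let $\sigma\in(2,h)$, $\alpha\in(0,1]$ and $\nu,\lambda,K\geq0$. Set $A=\nu(-\Delta)^\alpha$ and $B=\gamma+\lambda\Pi_K$. For every $\omega_0\in H^{\sigma-1}$ and every $Z\in\Path$ with $Z_0=0$, the equation
\[
\omega_t=\omega_0-\int_0^t(u\cdot\nabla\omega+A\omega+B\omega)\,d\tau+Z_t
\]
has a unique solution in $C([0,\infty);H^{\sigma-1})$. Its restriction to $[0,T]$ is a Borel function of $\omega_0$ and $Z|_{[0,T]}$.
\end{proposition}

\begin{proof}
Let
\[
z_t=Z_t-\int_0^tAe^{-(t-\tau)A}Z_\tau\,d\tau.
\]
The norm of $Ae^{-tA}$ from a Sobolev space to one of strictly lower order is integrable at $t=0$. Hence $Z\mapsto z$ is continuous on $\Path$. The unknown $v=\omega-z$ must solve
\[
\partial_tv+u\cdot\nabla v+Av=-u\cdot\nabla z-B(v+z).
\]
Since $z$ has one derivative more than $v$, the classical energy method \cite[Chapter 3]{MB} gives a local solution, which continues as long as $\|v\|_{\sigma-1}$ is bounded.

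On a finite time interval, the maximum principle \cite{CC} and the inequality $\|u\|_\infty\leq C\|v+z\|_\infty$ bound $\|\omega\|_\infty$ by Gronwall's lemma. For the velocity $V$ of $v$, the commutator estimate of \cite{KP} gives
\[
\frac d{dt}\|V\|_\sigma\leq C(1+\|Du\|_\infty)(1+\|V\|_\sigma),
\]
with $C$ depending on $\sup_t\|z_t\|_\sigma$. The logarithmic inequality
\[
\|Du\|_\infty\leq C(1+\|\omega\|_\infty)\log(2+\|u\|_\sigma)
\]
of \cite{BKM} then bounds $\|V\|_\sigma$, so the solution is global.

The $L^2$ estimate for the difference of two velocities gives uniqueness. It also gives continuous dependence on $(\omega_0,Z|_{[0,T]})$ in $C([0,T];H^{-1})$, which implies Borel dependence in $C([0,T];H^{\sigma-1})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wp}}

We recover the lost derivative in Lagrangian coordinates, in the spirit of \cite{EM}. Fix $\sigma\in(2,h)$ and apply Proposition \ref{prop:pathwise} with $\nu=\lambda=0$ and $Z=W+\int_0^\cdot f\,dt$. We obtain a unique solution $\omega$. It is adapted, and its velocity is continuous in $H^\sigma$.

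Let $X_t$ be the flow of $u$ and let $U_tv=v\circ X_t$. By Proposition \ref{prop:transport}, the operators $U_t$ and $U_t^{-1}$ are locally uniformly bounded on $H^\sigma$, and $U_t^{-1}$ is strongly continuous in $t$. So is $U_t$, because
\[
U_t-U_r=U_t(U_r^{-1}-U_t^{-1})U_r.
\]
Integration of the equation for $\omega-W$ along the flow gives
\[
e^{\gamma t}U_t(\omega_t-W_t)=\omega_0+\int_0^te^{\gamma r}U_r(f_r-\gamma W_r-u_r\cdot\nabla W_r)\,dr.
\]
The adapted family $e^{\gamma r}U_r$ is strongly $C^1$ from $H^\sigma$ to $L^2$, with derivative $e^{\gamma r}U_r(\gamma+u_r\cdot\nabla)$. We integrate by parts, first for Fourier truncations of $W$, and obtain
\[
e^{\gamma t}U_t\omega_t=\omega_0+\int_0^te^{\gamma r}U_rf_r\,dr+\int_0^te^{\gamma r}U_r\,dW_r.
\]
The covariance of $W$ has finite trace in $H^\sigma$, so the right-hand side is continuous in $H^\sigma$. The same is then true of $\omega$. As $\sigma<h$ is arbitrary, $\omega\in\Path$ almost surely. For $f=0$, the Markov property follows from uniqueness and from the independence of the increments of $W$.\qed

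\begin{thebibliography}{99}

\bibitem{AC} E. Anderes and S. Chatterjee, \emph{Consistent estimates of deformed isotropic Gaussian random fields on the plane}, Ann. Statist. \textbf{37} (2009), 2324--2350.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BFZ} R. Bai, C. Feng and H. Zhao, \emph{Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise}, arXiv:2606.29352.

\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. \textbf{94} (1984), 61--66.

\bibitem{BL} J. Bedrossian and M. Latocca, \emph{Non-invariance of Gaussian measures under the 2D Euler flow}, arXiv:2307.04214.

\bibitem{BF} H. Bessaih and B. Ferrario, \emph{Invariant measures for stochastic damped 2D Euler equations}, Comm. Math. Phys. \textbf{377} (2020), 531--549.

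\bibitem{CHT} J. Coe, M. Hairer and L. Tolomeo, \emph{Quasi-Gaussianity of the 2D stochastic Navier--Stokes equations}, arXiv:2510.13460.

\bibitem{CGV} P. Constantin, N. Glatt-Holtz and V. Vicol, \emph{Unique ergodicity for fractionally dissipated, stochastically forced 2D Euler equations}, Comm. Math. Phys. \textbf{330} (2014), 819--857.

\bibitem{CC} A. C\'ordoba and D. C\'ordoba, \emph{A maximum principle applied to quasi-geostrophic equations}, Comm. Math. Phys. \textbf{249} (2004), 511--528.

\bibitem{dSL} A.-S. de Suzzoni and M. Latocca, \emph{Obstruction to quasi-invariance of Gaussian measures under transport flows on Riemannian manifolds}, arXiv:2609.01105.

\bibitem{EM} D. G. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{Fer} B. Ferrario, \emph{Ergodic results for stochastic Navier--Stokes equation}, Stochastics Stochastics Rep. \textbf{60} (1997), 271--288.

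\bibitem{FM} F. Flandoli and B. Maslowski, \emph{Ergodicity of the 2-D Navier--Stokes equation under random perturbations}, Comm. Math. Phys. \textbf{172} (1995), 119--141.

\bibitem{FV} S. Friedlander and M. M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. \textbf{66} (1991), 2204--2206.

\bibitem{Ger} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem{GMR} N. Glatt-Holtz, J. C. Mattingly and G. Richards, \emph{On unique ergodicity in nonlinear stochastic partial differential equations}, J. Stat. Phys. \textbf{166} (2017), 618--649.

\bibitem{GV} N. Glatt-Holtz and V. Vicol, \emph{Local and global existence of smooth solutions for the stochastic Euler equations with multiplicative noise}, Ann. Probab. \textbf{42} (2014), 80--145.

\bibitem{HKN} M. Hairer, S. Kusuoka and H. Nagoji, \emph{Singularity of solutions to singular SPDEs}, arXiv:2409.10037.

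\bibitem{HM} M. Hairer and J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006), 993--1032.

\bibitem{KTW} K. H. Karlsen, H. Tang and F.-Y. Wang, \emph{Stochastic Euler equations with pseudo-differential noise: continuous and discontinuous perturbations in compressible and incompressible flows}, arXiv:2605.16963.

\bibitem{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{41} (1988), 891--907.

\bibitem{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations \textbf{20} (1995), 335--356.

\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A \textbf{3} (1991), 2644--2651.

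\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{NT} N. Nikov and L. Tolomeo, \emph{Gaussian measures under the Navier--Stokes and heat flows are mutually singular}, arXiv:2610.23591.

\bibitem{RRG} M. Rei\ss, M. Riedle and O. van Gaans, \emph{Delay differential equations driven by L\'evy processes: stationarity and Feller properties}, Stochastic Process. Appl. \textbf{116} (2006), 1409--1432.

\bibitem{Sch} M. Scheutzow, \emph{Exponential growth rates for stochastic delay differential equations}, Stoch. Dyn. \textbf{5} (2005), 163--174.

\bibitem{Tar} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 193--230.

\bibitem{Tol} L. Tolomeo, \emph{Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise}, Comm. Math. Phys. \textbf{377} (2020), 1311--1347.

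\bibitem{Wang} F.-Y. Wang, \emph{Harnack Inequalities for Stochastic Partial Differential Equations}, Springer, 2013.

\end{thebibliography}

\end{document}
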